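\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{notn}[subsection]{Notation}
\newtheorem{cont}[subsection]{Contents}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pf}{\mathrm{perf}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[The Andr\'e--Pink--Zannier conjecture in characteristic $p$]{The Andr\'e--Pink--Zannier conjecture for abelian varieties over function fields of characteristic $p$}
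\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} We prove an analogue of the Andr\'e--Pink--Zannier conjecture for abelian varieties over function fields of characteristic $p$, with no restriction on the Newton polygon, the monodromy, the degrees of the isogenies or the prime $p$. The intersection of an isogeny class with a subvariety of a central leaf is accounted for by finitely many families of Tate-linear subvarieties, whose parameters run through Frobenius orbits and constants. The Frobenius orbits disappear for isogenies of degree prime to $p$, and so do the constants if in addition the abelian variety is rigid. For abelian varieties with big monodromy we deduce that the isogeny class meets a nowhere dense subvariety of a leaf in only finitely many Frobenius orbits.
\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraic closure of $\mathbb F_p$ and let $K$ be an algebraically closed field of finite transcendence degree $e$ over $k$. Let $\mathcal A_g$ denote the moduli scheme over $\mathbb F_p$ of principally polarised abelian varieties of dimension $g$ with a full level $N$ structure, where $N\geq3$ is prime to $p$. Let $\cC\subseteq\mathcal A_{g,k}$ be a central leaf, that is, the smooth locally closed subvariety on which the polarised $p$-divisible group has a given geometric isomorphism class (see \cite{Oo}). The ordinary locus is an example. For an abelian variety $A$ over $K$ let $I(A)\subseteq\cC(K)$ denote the set of points whose abelian variety is isogenous to $A$, and let $I'(A)\subseteq I(A)$ be the subset where the isogeny can be chosen to have degree prime to $p$. The isogenies need not respect polarisations. Every prime-to-$p$ Hecke orbit lies in a set of the form $I'(A)$.

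In characteristic zero the conjecture of Andr\'e, Pink and Zannier (see \cite{An} and \cite{Pi}) says that the irreducible components of the Zariski closure of any subset of a Hecke orbit are weakly special. It was proved by Orr \cite{Or} for curves in $\mathcal A_g$ and by Richard and Yafaev \cite{RY} for Shimura varieties of abelian type. In characteristic $p$ the closure of a whole Hecke orbit is known by the work of Chai, Oort, D'Addezio and van Hoften (see \cite{Ch1} and \cite{DvH}). The problem for arbitrary subsets was raised by Lam and Shankar \cite{LS}. They solved it, on Shimura varieties of Hodge type, for the prime-to-$p$ Hecke orbit of an ordinary point with big monodromy over $\overline{\mathbb F_p(t)}$.

We treat every isogeny class in every leaf. The place of weakly special subvarieties is taken by the Tate-linear subvarieties of Chai and Oort (see Definition \ref{tate-linear}). In the ordinary locus these are the subvarieties which are linear in Serre--Tate coordinates. Two further phenomena have to be allowed for. First, the Frobenius orbit of a generic point of any $k$-subvariety is dense in that subvariety and lies in a single isogeny class. Second, $A$ may have a factor defined over $k$, and for points over $k$ no linearity is expected (see the introduction of \cite{LS}). The following definition, named by analogy with the $F$-sets of Moosa and Scanlon \cite{MS}, incorporates both.

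\begin{defn}\label{special} A subset $T\subseteq\cC(K)$ is \emph{$F$-special of length $r\geq1$} if there are a geometrically irreducible variety $Y$ over a finite subfield of $k$ with Frobenius endomorphism $\Fr$, a generic point $y\in Y(K)$, an irreducible locally closed $k$-subvariety $Z\subseteq Y^r\times\cC$ and a $k$-morphism $b:Z\to\mathbb A^d$ such that:
\begin{enumerate}
\item[$(i)$] the map $Z\to Y^r\times\mathbb A^d$ is dominant, and all irreducible components of its geometric fibres are Tate-linear subvarieties of $\cC$,
\item[$(ii)$] $T$ is the set of those $z\in\cC(K)$ for which there are $m_2,\ldots,m_r\in\mathbb Z$ such that $(y,\Fr^{m_2}y,\ldots,\Fr^{m_r}y,z)$ lies in $Z(K)$ and is mapped by $b$ into $\mathbb A^d(k)$.
\end{enumerate}
\end{defn}

Our main result says that nothing else occurs.

\begin{thm}\label{main} Let $A$ be an abelian variety over $K$ and let $V\subseteq\cC_K$ be a closed subvariety. Then $V(K)\cap I(A)$ is contained in the union of finitely many $F$-special subsets of $V(K)$.
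\end{thm}

In particular, if $V$ contains no Tate-linear subvariety of positive dimension, then the points of $V(K)\cap I(A)$ have bounded degree over the perfect closure of a finitely generated extension of $k$. Like the Mordell--Lang theorem in characteristic $p$ (see \cite{Hr}), Theorem \ref{main} has no content when $K=k$. For isogenies of degree prime to $p$ there are no Frobenius orbits:

\begin{thm}\label{prime-to-p} For $A$ and $V$ as above the set $V(K)\cap I'(A)$ is contained in the union of finitely many $F$-special subsets of $V(K)$ of length one.
\end{thm}

The constants are governed by monodromy. Fix a prime $\ell\neq p$. Choose a model of $A$ over a finitely generated extension of $k$, and let $M(A)$ be the identity component of the Zariski closure of the image of its Galois representation on $V_\ell(A)$. We call $A$ \emph{rigid} if $\End(A)\otimes\mathbb Q_\ell$ is the full commutant of $M(A)$. This is an $\ell$-adic variant of the condition of Faltings in \cite{Fa}. It holds, for example, when $V_\ell(A)$ is absolutely irreducible under $M(A)$, and it passes to powers. For such $A$ the conjecture holds in its original shape:

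\begin{thm}\label{rigid} Let $A$ be a rigid abelian variety over $K$. Then every irreducible component of the Zariski closure of a subset of $I'(A)$ is Tate-linear.
\end{thm}

\begin{thm}\label{big} Assume that $M(A)\cong\mathrm{Sp}_{2g}$, and let $V\subset\cC_K$ be a nowhere dense closed subvariety. Then $V(K)\cap I'(A)$ is finite, and $V(K)\cap I(A)$ is contained in finitely many orbits of the Frobenius endomorphism of $\mathcal A_g$.
\end{thm}

For the ordinary locus and $e=1$ the first claim of Theorem \ref{big} recovers the Siegel case of Theorem 1.2 of \cite{LS}. Whether Tate-linear subvarieties come from Shimura varieties is a separate question of Chai (see \cite{Gr}), which we do not address.

Our proof does not use Hecke correspondences. A $K$-valued point of the Igusa variety has a period, which compares it with its Taylor expansion. The periods of an isogeny class lie in a finite-dimensional unipotent $p$-adic Lie group on which Frobenius acts as a contraction. After rescaling by Frobenius, a sequence of periods therefore converges, and the limits are infinitesimal symmetries of the Zariski closure. Three familiar devices enter. We treat $x$ and $x^{p^n}$ as independent variables, as in Chai's rigidity theorem \cite{Ch2}. We use the polynomial divergence of unipotent orbits, as in the work of Ratner \cite{Ra}. We obtain algebraic fibrations from fields of definition of formal germs, as in the jet space method of Pillay and Ziegler \cite{PZ}. Theorems \ref{rigid} and \ref{big} also rely on the comparison of $\ell$-adic and $p$-adic monodromy groups due to P\'al \cite{Pa} and D'Addezio \cite{DA1}, and on D'Addezio's parabolicity theorem \cite{DA2}.

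\begin{cont} In the second section we recall Igusa varieties, define periods and collect some elementary lemmas. In the third section we study the infinitesimal symmetries of a family of subvarieties of a leaf, and show that their orbits are cut out by rational functions. In the fourth section we construct such symmetries from a sequence of isogenous points and deduce Theorems \ref{main} and \ref{prime-to-p}. Monodromy groups appear only in the last section, which contains the proofs of Theorems \ref{rigid} and \ref{big}.
\end{cont}

\section{Periods on Igusa varieties}

\begin{notn} Fix a point of $\cC(k)$, defined over a finite field $\mathbb F_q$ which we are free to enlarge, and let $\mathbb X$ be its polarised $p$-divisible group over $\mathbb F_q$. Unadorned products and tensor products of schemes and algebras are over $k$. Put $E=\End(\mathbb X_k)[1/p]$, and let $J\subset E^\times$ be the compact group of automorphisms of $\mathbb X_k$ preserving the polarisation. For a $k$-algebra $\Lambda$ put
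$$\mathfrak n(\Lambda)=\ker\big(\End(\mathbb X_\Lambda)[1/p]\to\End(\mathbb X_{\Lambda_{\mathrm{red}}})[1/p]\big),$$
and let $H(\Lambda)$ be the set of elements of $1+\mathfrak n(\Lambda)$ preserving the polarisation. Let $\Ig$ be the scheme, defined over $\mathbb F_q$, which classifies points $B$ of $\mathcal A_g$ together with an isomorphism $\rho:\mathbb X\to B[p^\infty]$ of polarised $p$-divisible groups.
\end{notn}

\begin{thm}[Caraiani--Scholze]\label{cs} The following hold.
\begin{enumerate}
\item[$(a)$] The scheme $\Ig$ is perfect, and it is a pro-\'etale $J$-torsor over $\cC^{\pf}$. It also classifies pairs $(B,\rho)$ where $B$ is taken up to $p$-power isogeny and $\rho$ is a quasi-isogeny.
\item[$(b)$] The functor $\mathfrak n$ is the universal cover of a connected $p$-divisible group $\mathcal N$ whose Tate module $T_p\mathcal N$ is $\mathfrak n\cap\End(\mathbb X)$. The elements of $\mathfrak n(\Lambda)$ are strictly triangular with respect to the slope decomposition of $\mathbb X_k$ up to isogeny.
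\end{enumerate}
\end{thm}
\begin{proof} See sections 4.1--4.3 of \cite{CS1} and sections 2.2--2.3 of \cite{CS2}. There the polarisation is only preserved up to a scalar. We fix this scalar to be $1$, which amounts to taking a fibre of a map to a profinite set.
\end{proof}

\begin{defn} It follows that $H$ is a group acting on $\Ig$ on the right. Suppose that $\xi,\xi'\in\Ig(\Lambda)$ agree over $\Lambda_{\mathrm{red}}$. Then their abelian schemes agree modulo a nilpotent ideal, so by the rigidity of quasi-isogenies there is a unique $h\in H(\Lambda)$ with $\xi'=\xi h$. We call $h$ the \emph{period} of the pair $(\xi,\xi')$.

A \emph{chart} is the pre-image in $\Ig$ of an affine open subset of $\cC$. Charts are affine and stable under $H$. A function $f$ on a chart involves only the restriction of $\rho$ to $\mathbb X[p^\nu]$ for some $\nu\geq1$, and then
\begin{equation}\label{continuity}
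f(\xi h)=f(\xi)\quad\text{whenever } h\in H(\Lambda)\cap(1+p^\nu\End(\mathbb X_\Lambda)).
\end{equation}

An \emph{infinitesimal algebra} over a field $\Omega$ is a local $\Omega$-algebra with residue field $\Omega$ whose maximal ideal consists of nilpotent elements. The basic example over $k$ is
$$R_d=k[t_1^{1/p^\infty},\ldots,t_d^{1/p^\infty}]/(t_1,\ldots,t_d).$$
By Theorem \ref{cs} the group $H$ is the union of the closed subschemes $H_\nu$ where $p^\nu h$ is an endomorphism, and each $H_\nu$ is the spectrum of an infinitesimal $k$-algebra. Note also that $H$, like every perfect scheme, takes the same value on $\Lambda$ and on the quotient of $\Lambda$ by a nilpotent ideal.
\end{defn}

\begin{defn}\label{tate-linear} A subgroup of $H$ is \emph{Tate-linear} if it is of the form $\exp(\mathfrak s)$, where $\mathfrak s\subseteq\mathfrak n$ is the universal cover of a $p$-divisible subgroup of $\mathcal N$ and is closed under the Lie bracket. Let $\Omega\supseteq k$ be algebraically closed, let $V\subseteq\cC_\Omega$ be an irreducible locally closed subvariety and let $\widetilde V\subseteq\Ig_\Omega$ be its reduced pre-image. We call $V$ \emph{Tate-linear} if, for every $z\in\widetilde V(\Omega)$ above some dense open subset of $V$, the subfunctor $\{h\mid zh\in\widetilde V\}$ of $H_\Omega$ is a Tate-linear subgroup. In other words the formal completions of $V$ at these points are Tate-linear in the sense of Chai and Oort (see section 2 of \cite{Gr}). Points are Tate-linear.
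\end{defn}

\begin{defn} Let $\varphi$ be the map on $\mathfrak n(\Lambda)$ and $H(\Lambda)$ induced by the $q$-th power map of $\Lambda$. By the functoriality of the relative Frobenius, $\varphi$ is conjugation by the Frobenius endomorphism of $\mathbb X$, which lies in $E^\times$. The Frobenius automorphism $\Fr$ of $\Ig$ satisfies $\Fr(\xi h)=\Fr(\xi)\varphi(h)$.

A subspace $W\subseteq\mathfrak n(\Lambda)$ is \emph{admissible} if it has finite dimension over $\mathbb Q_p$ and satisfies $WW\subseteq W$ and $EWE\subseteq W$. Since $\mathfrak n(\Lambda)$ is nilpotent and $E$ has finite dimension, every finite subset of $\mathfrak n(\Lambda)$ generates an admissible subspace. We call
$$G=H(\Lambda)\cap(1+W)$$
an \emph{admissible group}. It is the group of $\mathbb Q_p$-points of a unipotent algebraic group, and we give it the $p$-adic topology. Let $G_0=G\cap\End(\mathbb X_\Lambda)$, which is a compact open subgroup, and put $G_m=\varphi^m(G_0)$ for $m\in\mathbb Z$.
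\end{defn}

\begin{lemma}\label{contraction} The groups $G_m$ decrease with $m$, are normalised by $J$, exhaust $G$ and form a basis of neighbourhoods of $1$.
\end{lemma}
\begin{proof} The first two claims hold because $\varphi$ preserves endomorphisms and $\varphi(J)=J$. Let $u\in W\cap\End(\mathbb X_\Lambda)$ and $\nu\geq1$. The restriction of $u$ to $\mathbb X[p^\nu]$ vanishes modulo a finitely generated ideal of nilpotent elements, and this ideal is killed by a power of the $q$-th power map. So $\varphi^m(u)\in p^\nu\End(\mathbb X_\Lambda)$ for large $m$. Hence $\varphi^m$ tends to zero on $W$, which gives the other claims.
\end{proof}

\begin{notn} Fix a non-principal ultrafilter on $\mathbb N$. The phrase ``almost all $n$'', as well as limits and boundedness of sequences indexed by $n$, refer to this ultrafilter. Let $\Omega^*$ denote the ultrapower of a field $\Omega\supseteq k$. If $T$ is a quasi-compact $k$-scheme, a sequence $\xi_n\in T(\Omega)$ defines a point $\xi^*\in T(\Omega^*)$. When $T$ is integral we call the sequence \emph{generic} if $\xi^*$ lies over the generic point of $T_\Omega$. Two sequences of integers are \emph{separated} if the absolute value of their difference tends to infinity.
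\end{notn}

\begin{lemma}\label{independence} Let $\Omega\supseteq k$ be a perfect field and let $m_1,\ldots,m_r$ be pairwise separated sequences of integers. Then the images of the $r$ embeddings $\Omega\to\Omega^*$ given by $x\mapsto(x^{q^{m_{i,n}}})_n$ are algebraically independent over $k$.

In particular, let $Z_1,Z_2$ be geometrically irreducible varieties over $\mathbb F_q$, let $\xi_i\in Z_i(\Omega)$ lie over their generic points, and let $0,m,m'$ be pairwise separated. Then $(\Fr^{m_n}\xi_1,\Fr^{m'_n}\xi_2)$ is a generic sequence in $Z_1\times Z_2$.
\end{lemma}
\begin{proof} Let $x_1,\ldots,x_d\in\Omega$ be algebraically independent over $k$, and take a non-zero polynomial over $k$ in variables $X_{ij}$. For almost all $n$ the substitution $X_{ij}\mapsto x_j^{q^{m_{i,n}}}$ takes its monomials to distinct monomials in the $x_j$, so the result is non-zero.
\end{proof}

\begin{lemma}\label{density} Let $T$ be an integral affine $k$-scheme, let $\Lambda$ be an infinitesimal $\Omega$-algebra, and let $\xi_n\in T(\Lambda)$ be points whose reductions form a generic sequence. If $f\in\cO(T)\otimes\Lambda$ vanishes at almost all $\xi_n$, then $f=0$.
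\end{lemma}
\begin{proof} Write $f=\sum f_i\otimes\lambda_i$ with the $f_i$ linearly independent over $k$. Let $\mathfrak a$ be the ideal generated by the $\lambda_i$ and let $\mathfrak m$ be the maximal ideal. For every $\Omega$-linear form $\chi$ on $\mathfrak a/\mathfrak m\mathfrak a$ the function $\sum f_i\otimes\chi(\lambda_i)$ vanishes on a generic sequence, so it is zero. Hence all $\chi(\lambda_i)$ vanish. Thus $\mathfrak a=\mathfrak m\mathfrak a$, and $\mathfrak a=0$ by Nakayama's lemma.
\end{proof}

\begin{lemma}\label{taylor} Let $k\subseteq\Omega'\subseteq\Omega$ be perfect fields and let $\alpha:\Omega\to\Omega\otimes R_d$ be a homomorphism of $\Omega'$-algebras. Suppose that $x_1,\ldots,x_d\in\Omega$ satisfy $\alpha(x_i^{1/p^\nu})=x_i^{1/p^\nu}+t_i^{1/p^\nu}$ for all $i$ and $\nu$. Then the $x_i$ are algebraically independent over $\Omega'$.
\end{lemma}
\begin{proof} Let $Q(x)=0$ be a relation over $\Omega'$. Take its $p^\nu$-th root, apply $\alpha$, lift to $\Omega[t^{1/p^\infty}]$ and raise to the $p^\nu$-th power. We get $Q(x+t)\in(t_1^{p^\nu},\ldots,t_d^{p^\nu})$. For large $\nu$ this forces $Q=0$.
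\end{proof}

\section{Stabilisers and motions}

\begin{notn}\label{setup} Let $Y$ be a geometrically irreducible affine variety over $\mathbb F_q$ with an \'etale map $s=(s_1,\ldots,s_e):Y\to\mathbb A^e$, and identify $K$ with an algebraic closure of $k(Y)$. Let $y\in Y(K)$ be the generic point. Let $\cW$ be the group of $k$-automorphisms $a$ of $K$ such that $a(y)=\Fr^m(y)$ for some $m\in\mathbb Z$, called the degree of $a$. Every degree occurs. We assume that $e\geq1$; this is harmless, as we may enlarge $K$ in Theorems \ref{rigid} and \ref{big}, while the other two theorems are trivial for $K=k$.

Let $r\geq1$ and put $P=\Spec(K^{\otimes r})$. We let $H$ act on $P\times\Ig$ through the second factor. The scheme $P\times\Ig$ is a torsor over the perfection of $\Spec(k(Y)^{\otimes r})\times\cC$ under the profinite group $\Pi=\Aut(K/k(Y))^r\times J$.

Let $Z\subseteq Y^r\times\cC$ be an irreducible closed $k$-subvariety dominating $Y^r$. Let $\cZ$ be an irreducible component of its pre-image in $P\times\Ig$, with the reduced structure. It is a perfect scheme, and it is integral and surjective over the part of $Z$ above $\Spec(k(Y)^{\otimes r})$. The group $\Pi$ permutes such components transitively. The function field $\cF$ of $\cZ$ is Galois over $k(Z)^{\pf}$, and its Galois group is the stabiliser $\Gamma\subseteq\Pi$ of $\cZ$. Let $\eta\in\cZ(\cF)$ be the generic point.
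\end{notn}

\begin{defn} The \emph{stabiliser} of $\cZ$ is the subfunctor $S\subseteq H$ given by
$$S(\Lambda)=\{h\in H(\Lambda)\mid\cZ_\Lambda h\subseteq\cZ_\Lambda\}.$$
It is a closed subfunctor, since coordinate rings of $\cZ$ are free over $k$. In particular membership in $S$ can be tested after an injective extension of $\Lambda$. By (\ref{continuity}) the set $S(\Lambda)$ meets every admissible group $G$ in a closed subset. Since $h^{p^\nu-1}\to h^{-1}$ in $G$, it follows that $S$ is a group. For $h\in G$ put
$$v(h)=\sup\{m\mid h\in G_mS(\Lambda)\}\in\mathbb Z\cup\{\infty\}.$$
Then $v(h)=\infty$ if and only if $h\in S(\Lambda)$, and the set $\{h\in G_0\mid v(h)=0\}$ is compact.
\end{defn}

\begin{notn} For the proofs in this section we enlarge $q$ so that $Z$ is defined over $\mathbb F_q$; the statements do not depend on $q$. An element of $\cW$ of degree one, acting on every factor of $P$, and the Frobenius of $\Ig$ give an automorphism of $P\times\Ig$ above the Frobenius of $Y^r\times\cC$. Composing it with a suitable element of $\Pi$, we get a $k$-automorphism $\psi$ of $P\times\Ig$ which preserves $\cZ$. We also write $\psi$ for its action on $P$. We have
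$$\psi(\xi h)=\psi(\xi)\theta(h),$$
where $\theta$ is the composition of $\varphi$ and conjugation by an element of $J$. Hence $\theta$ preserves $S$ and every admissible group, $\theta(G_m)=G_{m+1}$, and $v(\theta(h))=v(h)+1$. A sequence in $\cZ$, or in $\cZ\times P$, is generic as soon as its image in $Z$, or in $Z\times Y^r$, is generic.
\end{notn}

\begin{prop}\label{stabiliser} The group $S$ is Tate-linear.
\end{prop}
\begin{proof} Let $G\subseteq H(\Lambda)$ be admissible. The closed subgroup $G\cap S(\Lambda)$ agrees near $1$ with the exponential of its Lie algebra. Both are stable under the contracting automorphism $\theta$ and its inverse, so they are equal. Therefore $\mathfrak s=\log(S)$ is a closed subfunctor of $\mathbb Q_p$-Lie algebras of $\mathfrak n$.

Multiplication by $p$ is injective on the quotient of the profinite group scheme $T_p\mathcal N$ by $\mathfrak s\cap T_p\mathcal N$. The Cartier dual of this quotient is thus a subgroup of the dual of $\mathcal N$ on which $p$ is surjective, that is, a $p$-divisible subgroup. Hence $\mathfrak s\cap T_p\mathcal N$ is the Tate module of a $p$-divisible subgroup of $\mathcal N$, whose universal cover is $\mathfrak s$.
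\end{proof}

\begin{lemma}\label{limit} Let $T$ be an integral affine $k$-scheme and let $\Lambda$ be an infinitesimal $\Omega$-algebra. Let $(\xi_n,a_n)\in(\cZ\times T)(\Lambda)$ be points whose reductions form a generic sequence, and let $h_n\to h$ in an admissible subgroup of $H(\cO(T)\otimes\Lambda)$. If $\xi_nh_n(a_n)\in\cZ(\Lambda)$ for almost all $n$, then $h\in S(\cO(T)\otimes\Lambda)$.
\end{lemma}
\begin{proof} Let $U$ be a chart such that $P\times U$ meets $\cZ$, and let $f$ be a function on $P\times U$ vanishing on $\cZ$. By (\ref{continuity}) we have $f(\xi_nh(a_n))=f(\xi_nh_n(a_n))=0$ for almost all $n$. By Lemma \ref{density} the function $(\xi,a)\mapsto f(\xi h(a))$ vanishes identically for $\xi$ in $\cZ$.
\end{proof}

The next lemma says that, at the generic point, all small displacements within an admissible group come from the stabiliser.

\begin{lemma}\label{gap} Let $\Lambda$ be an infinitesimal algebra over a perfect field, and let $\xi\in\cZ(\Lambda)$ lie over the generic point of $\cZ$.
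\begin{enumerate}
\item[$(i)$] Every admissible group $G\subseteq H(\Lambda)$ contains a neighbourhood of $1$ in which $\xi h\in\cZ(\Lambda)$ implies $h\in S(\Lambda)$.
\item[$(ii)$] If $h\in H(\Lambda)$ and $\xi h^m\in\cZ(\Lambda)$ for all $m\geq0$, then $h\in S(\Lambda)$.
\end{enumerate}
\end{lemma}
\begin{proof} Suppose that $h_n\to1$, with $\xi h_n\in\cZ(\Lambda)$ and $h_n\notin S(\Lambda)$. The integers $m_n=v(h_n)$ tend to infinity. Write $\theta^{-m_n}(h_n)\in u_nS(\Lambda)$ with $u_n\in G_0$ and $v(u_n)=0$. The limit $u$ of the $u_n$ satisfies $v(u)=0$. On the other hand $\psi^{-m_n}(\xi)u_n\in\cZ(\Lambda)$, and the reductions of the points $\psi^{-m_n}(\xi)$ form a generic sequence by Lemma \ref{independence}. So $u\in S(\Lambda)$ by Lemma \ref{limit}, a contradiction. This proves $(i)$. In $(ii)$ we get $h^{p^\nu}\in S(\Lambda)$ for large $\nu$, and Proposition \ref{stabiliser} gives the claim.
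\end{proof}

\begin{cor}\label{fibre} Let $\Omega\supseteq\cF$ be a field. Let $L\subseteq\Omega$ be a perfect subfield containing $\cO(P)$ such that $L\cF$ has transcendence degree $\dim Z-re$ over $L$. If $h\in H(L\otimes R_e)$ and $\eta h\in\cZ(\Omega\otimes R_e)$, then $h\in S(L\otimes R_e)$.
\end{cor}
\begin{proof} We may assume that $\Omega=L\cF$. The scheme $\cZ\times_P\Spec(L)$ is perfect, hence reduced. By the hypothesis on the transcendence degree $\eta$ defines one of its generic points, so the local ring there is $\Omega$. The point $\eta h$ therefore corresponds to an $L$-algebra homomorphism $\Omega\to\Omega\otimes R_e$. Its $R_e$-linear extension $\alpha$ fixes $h$ and sends $\eta$ to $\eta h$. Hence $\eta h^m=\alpha^m(\eta)$ lies in $\cZ$ for all $m\geq0$, and Lemma \ref{gap} applies.
\end{proof}

\begin{defn} Let $\Lambda_0$ be an infinitesimal $k$-algebra with maximal ideal $\mathfrak m$. Let $\sigma$ be an automorphism of the $\Lambda_0$-scheme $P_{\Lambda_0}$ which is the identity modulo $\mathfrak m$, and let $h\in H(\cO(P)\otimes\Lambda_0)$. The pair $\mu=(\sigma,h)$ is a \emph{motion} over $\Lambda_0$ if the automorphism
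$$\mu(a,z)=(\sigma(a),z\,h(a))$$
of $(P\times\Ig)_{\Lambda_0}$ maps $\cZ_{\Lambda_0}$ into itself.

A motion restricts to an automorphism of $\cZ_{\Lambda_0}$. Indeed on each chart it induces a surjective endomorphism of the coordinate ring which is the identity modulo $\mathfrak m$. The ideal $\mathfrak a\subseteq\Lambda_0$ generated by the coefficients of an element of its kernel satisfies $\mathfrak a=\mathfrak m\mathfrak a$, so it is zero. In particular motions act on $\cF\otimes\Lambda_0$. Let $\cF_1\subseteq\cF$ be the subfield fixed by all motions. The universal points of the schemes $S\cap H_\nu$ are motions with $\sigma=\mathrm{id}$, so the functions in $\cF_1$ are invariant under $S$. Conjugation by $\psi$, or by an element of $\Gamma$, takes motions to motions.
\end{defn}

\begin{lemma}\label{shear} Let $\mu=(\sigma,h)$ be a motion over $\Lambda_0$. Let $\Lambda_1$ be an infinitesimal $\cF$-algebra and let $x\in H(\Lambda_1)$ satisfy $\eta x\in\cZ(\Lambda_1)$. Then $h^{-1}xh\in xS$ in the group $H(\cO(P)\otimes\Lambda)$, where $\Lambda=\Lambda_0\otimes\Lambda_1$.
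\end{lemma}
\begin{proof} Choose an admissible group $G\subseteq H(\cO(P)\otimes\Lambda)$ containing $h$ and $x$, and put
$$x_i=\theta^{-i}(h)^{-1}\,x\,\theta^{-i}(h)\qquad(i\geq0).$$
We first show that $v(x_i)$ is bounded below. If not, choose $i_n$ such that $m_n=-v(x_{i_n})$ tends to infinity. Then $i_n\to\infty$, and so
$$i_n-m_n=v(h^{-1}\theta^{i_n}(x)h)\longrightarrow\infty.$$
Let $a\in P(\cF)$ be the image of $\eta$, and put $a_n=\psi^{i_n}(a)$. Apply $\psi^{m_n-i_n}\mu\psi^{i_n}$ to the points $\eta$ and $\eta x$ of $\cZ(\Lambda)$. If $\xi_n$ is the image of the first, then the image of the second is $\xi_n\cdot\theta^{m_n}(x_{i_n})(a_n)$. The reduction of $(\xi_n,a_n)$ is $(\psi^{m_n}\eta,\psi^{i_n}a)$, which is a generic sequence by Lemma \ref{independence}. Write $\theta^{m_n}(x_{i_n})\in u_nS$ with $u_n\in G_0$ and $v(u_n)=0$. The limit $u$ has $v(u)=0$, but it lies in $S$ by Lemma \ref{limit}. This is a contradiction.

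Now let $f$ be a polynomial function on $G$ which is right invariant under the algebraic subgroup $G\cap S$. By the above the sequence $c_i=f(x_i)-f(x)$ is bounded. It is obtained by evaluating a polynomial without constant term at $\theta^{-i}(\log h)$, and all eigenvalues of $\theta^{-1}$ on the Lie algebra of $G$ have absolute value greater than $1$. So $(c_i)$ satisfies a linear recurrence whose characteristic roots all have absolute value greater than $1$. Solving for the earliest term, we get $c_i=\sum_{j\geq1}\lambda_jc_{i+j}$ with finitely many constants $\lambda_j$ of absolute value less than $1$. A bounded sequence with this property is zero, so $f(x_0)=f(x)$. The quotient of a unipotent group by an algebraic subgroup is affine, so such functions $f$ separate cosets, and the claim follows.
\end{proof}

\begin{notn} Let $\Phi=\{x\mid\eta x\in\cZ\}$, a closed subfunctor of $H_\cF$. It is the formal germ at $\eta$ of the fibre of $\cZ\to P$. For a $k$-algebra homomorphism $\alpha:\cF\to\Lambda$ let $\Phi(\alpha)=\{x\mid\alpha(\eta)x\in\cZ\}\subseteq H_\Lambda$ denote its base change.
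\end{notn}

\begin{prop}\label{invariants} The following hold.
\begin{enumerate}
\item[$(i)$] The field $\cF_1$ is perfect, and it is algebraic over $\cF_1\cap k(Z)$.
\item[$(ii)$] If $\alpha,\beta:\cF\to\Lambda$ agree on $\cF_1$, then $\Phi(\alpha)=\Phi(\beta)$.
\item[$(iii)$] Let $\Lambda$ be an infinitesimal $\cF$-algebra and let $\alpha:\cF\to\Lambda$ be a homomorphism of $\cF_1$-algebras with $\alpha(\eta)=\eta h$ for some $h\in H(\Lambda)$. Then $h\in S(\Lambda)$.
\end{enumerate}
\end{prop}
\begin{proof} The field $\cF_1$ is stable under $\Gamma$, so it is algebraic over $\cF_1\cap k(Z)^{\pf}$. This intersection is stable under $\psi^{-1}$. Every $f\in k(Z)^{\pf}$ is defined over some $\mathbb F_{q^m}$, and then $f\circ\psi^{-m}=f^{1/q^m}$. So the intersection is perfect, and $(i)$ follows.

For each $\nu$ choose a $k$-basis of $\cO(H_\nu)$, and split it into two parts $(\epsilon_i)$ and $(\epsilon'_j)$ such that the $\epsilon_i$ give an $\cF$-basis of $\cO(\Phi\cap H_{\nu,\cF})$. The ideal of this subscheme has a basis of the form $\epsilon'_j-\sum_ic_{ij}\epsilon_i$. Let $\cF_0\subseteq\cF$ be generated over $k$ by the $c_{ij}$ for all $\nu$. From the shape of the basis we see that $\Phi(\alpha)\subseteq\Phi(\beta)$ if and only if $\alpha$ and $\beta$ agree on $\cF_0$.

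Let $\mu=(\sigma,h)$ be a motion over $\Lambda_0$. Let $\alpha:\cF\to\cF\otimes\Lambda_0$ be the induced map, let $\beta$ be the inclusion, and let $a\in P(\cF)$ be the image of $\eta$. Since $\mu(\eta)x=\mu(\eta\,h(a)xh(a)^{-1})$, we have $\Phi(\alpha)=h(a)^{-1}\Phi(\beta)h(a)$. By Lemma \ref{shear}, applied to the universal points of the schemes $\Phi\cap H_{\nu,\cF}$, the right hand side is contained in $\Phi(\beta)S=\Phi(\beta)$. So $\mu$ fixes $\cF_0$. Hence $\cF_0\subseteq\cF_1$, which gives $(ii)$.

In $(iii)$ we get $h^{-1}\Phi_\Lambda=\Phi(\alpha)=\Phi_\Lambda$. So all powers of $h$ lie in $\Phi$, and Lemma \ref{gap} applies.
\end{proof}

\section{Sequences of isogenous points}

\begin{notn} Let $A$ and $V$ be as in Theorem \ref{main}. Choose $q$ and $Y$ as in Notation \ref{setup} such that $A$ and $V$ are defined over $\mathbb F_q(Y)$. Let $\tau:K\to K\otimes R_e$ be the unique $k$-algebra homomorphism which reduces to the identity and satisfies
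$$\tau(s_i^{1/p^\nu})=s_i^{1/p^\nu}+t_i^{1/p^\nu}\quad\text{for all $i$ and $\nu$}.$$
Put $\cR=K[t_1^{1/p^\infty},\ldots,t_e^{1/p^\infty}]$. If $X$ is $H$, $S$ or a perfect scheme, we write $X(\cR)$ for the common value of $X$ on the quotients $\cR/(t_1^{q^m},\ldots,t_e^{q^m})$, $m\in\mathbb Z$. Thus $X(\cR)=X(K\otimes R_e)$, and the substitutions $t\mapsto t^{q^m}$ act on this set for all $m\in\mathbb Z$.

For $a\in\cW$ of degree $m$ let $\hat a$ be the automorphism of $\cR$ which is $a$ on $K$ and sends $t$ to $t^{q^m}$. It is the composition of the $q^m$-th power map and an element of $\Aut(K/\mathbb F_q(Y))$ acting on the coefficients. Both commute with $\tau$, so $\tau a=\hat a\tau$ as $\cR$-valued points of $\Spec(K)$. Finally, for $z\in\Ig(K)$ define $c(z)\in H(\cR)$ by $\tau(z)=z\,c(z)$.
\end{notn}

\begin{lemma}\label{finite-rank} There is an admissible group $G\subseteq H(K\otimes R_e)$ which contains $c(z)$ for every $z\in\Ig(K)$ above $I(A)$. It can be chosen so that $\hat a(G_m)=G_{m+\deg a}$ for all $a\in\cW$ and $m\in\mathbb Z$. The elements $c(z)$ with $z$ above $I'(A)$ lie in a compact subset of $G$.
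\end{lemma}
\begin{proof} Let $z=(B,\rho)$. If $\iota_B:\tau^*B\to B_{K\otimes R_e}$ is the quasi-isogeny lifting the identity, then $c(z)=\rho^{-1}\iota_B\,\tau^*\rho$. Let $z'=(B',\rho')$ and let $f:B\to B'$ be an isogeny. Then $\iota_{B'}\,\tau^*f=f\iota_B$ by rigidity. The quasi-isogeny $\gamma=\rho'^{-1}f\rho$ of $\mathbb X_K$ is defined over $k$, so it lies in $E^\times$ and is fixed by $\tau$. Therefore
$$c(z')=\gamma\,c(z)\gamma^{-1}.$$
So the admissible subspace $W$ generated by $c(z)-1$ is the same for all $z$ above $I(A)$. The group $\Aut(K/\mathbb F_q(Y))$ permutes these points and preserves $E$. Hence it preserves $W$ and $G_0$, which gives the second claim. If $f$ has degree prime to $p$, then $\gamma$ lies in the compact group $\End(\mathbb X_k)^\times$, which gives the third.
\end{proof}

\begin{notn}\label{frame} Let $(z_n)$ be a sequence in $V(K)\cap I(A)$. A \emph{frame} is a tuple $(m_1,\ldots,m_r)$ of pairwise separated sequences of integers, one of which is zero. We order it so that $m_{1,n}<\cdots<m_{r,n}$ for almost all $n$. Given a frame, let $y_i\in Y(K^*)$ be defined by the sequence $\Fr^{m_{i,n}}(y)$, and let $Z\subseteq Y^r\times\cC$ be the Zariski closure over $k$ of $(y_1,\ldots,y_r,z^*)$. It dominates $Y^r$ by Lemma \ref{independence}. So $\dim Z-re$ is the transcendence degree of $z^*$ over $k(y_1,\ldots,y_r)$. We choose a frame for which this number is minimal, and among these one for which $r$ is minimal.

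We apply the previous section to this $Z$. For almost all $n$ the point
$$(\Fr^{m_{1,n}}y,\ldots,\Fr^{m_{r,n}}y,z_n)$$
lies in $Z$, and we lift it to a point
$$\xi_n=(a_{1,n},\ldots,a_{r,n},\tilde z_n)\in\cZ(K).$$
Here $a_{i,n}\in\cW$ has degree $m_{i,n}$. The point $\xi^*$ lies over the generic point of $\cZ$, and we use it to regard $\cF$ as a subfield of $K^*$, so that $\xi^*=\eta$. Let $G$ be as in Lemma \ref{finite-rank}. Since $\hat a$ is $k$-linear it preserves $S(\cR)$, and so $v(\hat a(h))=v(h)+\deg a$ for $h\in G$ and $a\in\cW$.

Let $\sigma_i$ be the automorphism of $P_{R_e}$ given by $\tau$ on the $i$-th factor. For $h_i\in G$ let $\mu_i=(\sigma_i,h_i)$, where $h_i$ is pulled back to $P$ from the $i$-th factor. Using the parameter $t^{q^{m_{i,n}}}$ in place of $t$, we get from $\mu_i$ a permutation $\mu_{i,n}$ of $(P\times\Ig)(\cR)$. On a point whose $i$-th coordinate is $a_{i,n}$, it changes this coordinate to $\hat a_{i,n}\tau=\tau a_{i,n}$ and multiplies the last coordinate by $\hat a_{i,n}(h_i)$. If $\mu_i$ is a motion, then $\mu_{i,n}$ permutes $\cZ(\cR)$.
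\end{notn}

The following proposition is the main step of the proof.

\begin{prop}\label{flows} There are $h_1,\ldots,h_r\in G$ such that $\mu_1,\ldots,\mu_r$ are motions and
$$\mu_{r,n}^{-1}\cdots\mu_{1,n}^{-1}(\tau(\xi_n))\in\xi_nS(\cR)$$
for almost all $n$.
\end{prop}
\begin{proof} Let $1\leq i\leq r+1$, and suppose that the motions $\mu_1,\ldots,\mu_{i-1}$ have been constructed. Applying $\mu_{i-1,n}^{-1}\cdots\mu_{1,n}^{-1}$ to $\tau(\xi_n)$ we get
\begin{equation}\label{partial}
(a_{1,n},\ldots,a_{i-1,n},\tau a_{i,n},\ldots,\tau a_{r,n},\tilde z_nx_n)\in\cZ(\cR),
\end{equation}
where $x_n=c(\tilde z_n)\hat a_{1,n}(h_1)^{-1}\cdots\hat a_{i-1,n}(h_{i-1})^{-1}\in G$.

We first explain how to rescale (\ref{partial}). Let $w_n\in\cW$ have degree $\kappa_n$, and suppose that $v(x_n)-\kappa_n$ is bounded below. Then $x_n\in\hat w_n(u_n)S(\cR)$ with $u_n$ in a compact subset of $G$. Let $u$ be the limit of the $u_n$. In (\ref{partial}) replace $x_n$ by $\hat w_n(u_n)$ and substitute $t\mapsto t^{q^{-\kappa_n}}$. We get a point of $\cZ(K\otimes R_e)$ whose last coordinate is $\tilde z_n\cdot(w_n\otimes1)(u_n)$. For $j\geq i$ its $j$-th coordinate is $(a_{j,n}\otimes1)\tau$ followed by the substitution $t\mapsto t^{q^{m_{j,n}-\kappa_n}}$.

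Let $U$ be a chart containing almost all $\tilde z_n$, and let $f$ be a function on $P\times U$. For almost all $n$ the value of $f$ at the rescaled point is not affected by the following two changes.
\begin{enumerate}
\item[$(a)$] We may replace $u_n$ by $u$, because of (\ref{continuity}).
\item[$(b)$] For every $j\geq i$ with $m_{j,n}-\kappa_n\to\infty$ we may replace the $j$-th coordinate by $a_{j,n}$. Indeed $f$ involves only finitely many elements of $K$, and their images under $\tau$ are polynomials in $t^{1/p^\nu}$ for some fixed $\nu$.
\end{enumerate}

We claim that the following is impossible: $v(x_n)$ is finite for almost all $n$, and $m_{j,n}-v(x_n)\to\infty$ for all $j$ with $i\leq j\leq r$. If this were the case, we could take $\kappa_n=v(x_n)$ and $u_n\in G_0$ with $v(u_n)=0$, so that $u\notin S$. Let $f$ vanish on $\cZ$. By $(a)$ and $(b)$ we have $f(\xi_n\cdot(w_n\otimes1)(u))=0$ for almost all $n$. The left hand side is the value at $(\xi_n,w_n)$ of a fixed element of $\cO(P\times U)\otimes K\otimes R_e$. Hence
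$$\eta\cdot(w^*\otimes1)(u)\in\cZ(K^*\otimes R_e).$$
Let $L\subseteq K^*$ be the perfect field generated by $a_1^*(K),\ldots,a_r^*(K)$ and $w^*(K)$. Then $L\cF$ has transcendence degree $\dim Z-re$ over $L$. If $\kappa$ is separated from all the $m_j$, this follows from the minimality of the frame. Otherwise $w^*(K)=a_j^*(K)$ for some $j$, and it is clear. So $(w^*\otimes1)(u)\in S$ by Corollary \ref{fibre}, and hence $u\in S$. This contradiction proves the claim.

For $i=r+1$ the claim says that $x_n\in S(\cR)$ for almost all $n$, which is the formula in the proposition. For $i\leq r$ it says that $v(x_n)-m_{i,n}$ is bounded below. In this case we rescale with $w_n=a_{i,n}$ and put $h_i=u$. By $(a)$ and $(b)$ every $f$ vanishing on $\cZ$ vanishes at $\mu_i(\xi_n)$ for almost all $n$. So $\mu_i(\eta)\in\cZ(K^*\otimes R_e)$. Since $\eta$ is the generic point of the integral scheme $\cZ$, this means that $\mu_i$ is a motion.
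\end{proof}

\begin{prop}\label{fibration} Let $b=(b_1,\ldots,b_d)$ be a transcendence basis of $\cF_1$ over $k$ contained in $k(Z)$. There is a dense open $Z^\circ\subseteq Z$ such that $(Z^\circ,b)$ satisfies condition $(i)$ of Definition \ref{special}. Moreover $b(\xi_n)\in\mathbb A^d(k)$ for almost all $n$.
\end{prop}
\begin{proof} Such a basis exists by Proposition \ref{invariants}. The motion $\mu_i$ fixes $\cF_1$ and all factors of $\cO(P)$ except the $i$-th. So by Lemma \ref{taylor} the functions $s(y_1),\ldots,s(y_r),b$ are algebraically independent, which gives the dominance. Complete them by $f_1,\ldots,f_\delta$ to a transcendence basis of $k(Z)$. Choose an affine $Z^\circ$ such that this basis defines an \'etale map from $(Z^\circ)^{\pf}$ to a perfect affine space. Let $\widetilde Z$ be the connected component of $(Z^\circ)^{\pf}\times_{\cC^{\pf}}\Ig$ dominated by $\cZ$. It is pro-\'etale over the same affine space, and $\cO(\widetilde Z)\subseteq\cF$.

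There is a unique homomorphism $\alpha:\cO(\widetilde Z)\to\cO(\widetilde Z)\otimes R_\delta$ which reduces to the identity, sends $f_j^{1/p^\nu}$ to $f_j^{1/p^\nu}+t_j^{1/p^\nu}$, and fixes the other coordinates and their roots. Let $h\in H(\cO(\widetilde Z)\otimes R_\delta)$ be the period of the pair formed by the universal point and its image under $\alpha$. The map $\alpha$ extends uniquely to $\cF$. The extension fixes $\cO(P)$ and $\cF_1$, since these are separably algebraic over the perfect field generated by the fixed coordinates. So $\alpha(\eta)=\eta h$, and $h\in S$ by part $(iii)$ of Proposition \ref{invariants}.

Now take a geometric point of $\widetilde Z$. Modulo a nilpotent ideal, each of its infinitesimal deformations inside its fibre over $(Y^r\times\mathbb A^d)^{\pf}$ is a specialisation of $\alpha$, so its period lies in $S$. Conversely $S$ preserves $\widetilde Z$ and these fibres, because it does so at the generic point. By Proposition \ref{stabiliser} the components of the geometric fibres of $Z^\circ\to Y^r\times\mathbb A^d$ are therefore Tate-linear.

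Finally, almost all $\xi_n$ lie above $Z^\circ$. Since $\cF_1$ is perfect, $b$ is invariant under $S$ and under the $\mu_i$ as a map to $(\mathbb A^d)^{\pf}$. So Proposition \ref{flows} gives $b(\tau(\xi_n))=b(\xi_n)$, that is, $\tau$ fixes the perfect field generated over $k$ by $b(\xi_n)$. By Lemma \ref{taylor} the elements $s_1,\ldots,s_e$ are algebraically independent over this subfield of $K$, so it is $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}] Let $(z_n)$ be any sequence in $V(K)\cap I(A)$. Reorder the factors of $Y^r$ so that the zero sequence of the frame comes first. By Proposition \ref{fibration} almost all $z_n$ lie in the $F$-special set $T$ attached to $(Z^\circ,b)$. Let $\mathcal V\subseteq Y\times\cC$ be a closed subvariety whose fibre over $y$ is $V$. It contains $(y,z^*)$, so it contains the corresponding projection of $Z$. Hence $T\subseteq V(K)$.

Since $K$ is countable, there are only countably many $F$-special subsets $T_1,T_2,\ldots$ of $V(K)$. If the theorem were false, we could choose $z_n$ outside $T_1\cup\cdots\cup T_n$, contradicting the previous paragraph.
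\end{proof}

\begin{proof}[Proof of Theorem \ref{prime-to-p}] By the same argument it is enough to show that $r=1$ in Notation \ref{frame} when all $z_n$ lie in $I'(A)$. Suppose that $m_i\neq0$ and that $s_1(y_i),\ldots,s_e(y_i)$ are algebraically independent over the field generated by $z^*$ and the other $y_j$. Then deleting $m_i$ from the frame does not change $\dim Z-re$, which contradicts the minimality of $r$. We show that this happens whenever $r>1$.

Suppose first that $m_1\neq0$, so that $m_{1,n}\to-\infty$. The elements $c(\tilde z_n)$ lie in a compact set by Lemma \ref{finite-rank}, so $\hat a_{1,n}^{-1}(c(\tilde z_n))\to1$. In the first step of the proof of Proposition \ref{flows} we may therefore take $h_1=1$. Then $\mu_1$ fixes the coordinates on $\Ig$ and the other factors of $P$, and Lemma \ref{taylor} gives the independence for $i=1$.

Suppose next that $m_r\neq0$, so that $m_{r,n}\to\infty$. For $1\leq j\leq e$ regard $K$ as the algebraic closure of the rational function field in $s_j$ over the algebraic closure of $k(s_i\mid i\neq j)$, and let $\mathrm{ht}_j$ be the corresponding Weil height. The elements of $K^*$ represented by sequences of height $o(q^{m_{r,n}})$ form an algebraically closed subfield $K_j^*$. It contains the coordinates of $y_1,\ldots,y_{r-1}$ and the elements $s_i(y_r)$ for $i\neq j$, but it does not contain $s_j(y_r)$.

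The determinant of the Hodge bundle is ample on the minimal compactification of $\mathcal A_g$, and the associated height of a point is the normalised degree of the Hodge bundle of its semi-abelian model (see chapter V of \cite{FC}). An isogeny of degree prime to $p$ induces an isomorphism of these Hodge bundles. So the $z_n$ have bounded height, and $K_j^*$ contains the coordinates of $z^*$, too. As $j$ is arbitrary, this gives the independence for $i=r$.
\end{proof}

\section{Monodromy and rigidity}

\begin{notn} Let $X$ be an irreducible $k$-variety carrying an abelian scheme. Let $M(X)$ be the identity component of the Zariski closure of the image of the Galois group of $k(X)$ on the $\ell$-adic Tate module. It is a semi-simple group. If the abelian scheme comes from a map $X\to\cC$, we choose a component $\widetilde X$ of $X^{\pf}\times_{\cC^{\pf}}\Ig$ and let $J(X)\subseteq J$ be its generic Galois group. If $X$ is universally homeomorphic to a smooth variety, then a map $X'\to X$ gives inclusions $M(X')\subseteq M(X)$ and $J(X')\subseteq J(X)$ for compatible choices.
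\end{notn}

\begin{thm}[P\'al, D'Addezio]\label{monodromy} Let $X$ be a smooth connected $k$-variety carrying an abelian scheme with constant Newton polygon. Let $\mathbf G^\dagger(X)$ and $\mathbf G(X)$ be the monodromy groups of its overconvergent and its convergent Dieudonn\'e isocrystal at a $k$-point.
\begin{enumerate}
\item[$(a)$] The identity component of $\mathbf G^\dagger(X)$ is semi-simple, and it has the same dimension as $M(X)$.
\item[$(b)$] The group $\mathbf G(X)$ is the stabiliser of the slope filtration in $\mathbf G^\dagger(X)$.
\end{enumerate}
\end{thm}
\begin{proof} For $(a)$ see Theorem 1.4 and section 4 of \cite{Pa} in the case of curves, and \cite{DA1} in general. Claim $(b)$ is Theorem 1.1.1 of \cite{DA2}.
\end{proof}

\begin{prop}\label{fixed} Let $X'\to X\to\cC$ be maps of irreducible $k$-varieties, with $X$ smooth and $M(X')=M(X)$. Let $S$ be a Tate-linear subgroup normalised by $J(X)$. Let $\Lambda=\Omega\otimes R_d$, where $\Omega$ is a perfect field, and let $h\in H(\Lambda)$. Assume either that $h$ is the period of a pair of points of $\widetilde X(\Lambda)$, or that $M(X)=\mathrm{Sp}_{2g}$. If $h^{-1}jhj^{-1}\in S(\Lambda)$ for all $j$ in an open subgroup of $J(X')$, then $h\in S(\Lambda)$.
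\end{prop}
\begin{proof} We may assume that $X'$ is smooth. Let $D$ be the Dieudonn\'e isocrystal of $\mathbb X_k$. A $k$-point of $\widetilde X'$ embeds the monodromy groups in $\mathrm{GL}(D)$. By Theorem \ref{monodromy} the groups $\mathbf G^\dagger(X')\subseteq\mathbf G^\dagger(X)$ have the same semi-simple Lie algebra $\mathfrak g$. It is stable under Frobenius, so it is graded by slopes. Write $\mathfrak g=\mathfrak g_0\oplus\mathfrak g'$, where $\mathfrak g_0$ has slope zero and $\mathfrak g'$ is the sum of the other pieces. Then $\mathfrak g_0$ contains a Cartan subalgebra, and $\mathfrak g'$ is a sum of root spaces.

The Zariski closure of $J(X')$ is the monodromy group of the graded isocrystal (see section 3.3 of \cite{DA2}). By part $(b)$ of Theorem \ref{monodromy} its Lie algebra is $\mathfrak g_0$. Hence every open subgroup of $J(X')$ contains an element $j$ which does not have the eigenvalue $1$ on $\mathfrak g'$.

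Next we show that the Dieudonn\'e realisation of $\log h$ lies in $\mathfrak g'\otimes B$, where $B=B^+_{\mathrm{cris}}(\Lambda)$. (For closely related statements see \cite{DvH} and \cite{Gr}.) Since $\log h$ is strictly triangular, it is enough to show that $h$ acts through $\mathbf G^\dagger(X)(B)$. This is clear when $M(X)=\mathrm{Sp}_{2g}$. In the other case we may assume that the two points have the same image in $X$, after dividing $\Lambda$ by the ideal generated by suitable roots of the $t_i$. The horizontal sections of any tensor construction on the Dieudonn\'e isocrystal of $X$ span a constant sub-$F$-isocrystal. Over $\widetilde X$ its inclusion becomes a morphism of constant $F$-isocrystals on a connected perfect scheme, so it is constant. It follows that $h$ fixes all tensors invariant under $\mathbf G^\dagger(X)$. These tensors cut out this reductive group, as required.

The Dieudonn\'e functor over $\Lambda$ is faithful up to isogeny by Theorem A of \cite{SW}. Let $\mathfrak w$ be the finite-dimensional nilpotent $\mathbb Q_p$-Lie algebra generated by the conjugates of $\log h$ under the powers of $j$. It embeds in $\mathfrak g'\otimes B$, so $j$ does not have the eigenvalue $1$ on it. By induction along the central series, the map $x\mapsto x^{-1}jxj^{-1}$ is bijective both on $\exp(\mathfrak w)$ and on its subgroup $\exp(\mathfrak w)\cap S(\Lambda)$. The claim follows.
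\end{proof}

\begin{cor}\label{constant} If $X\to\cC$ is not constant, then $M(X)\neq1$.
\end{cor}
\begin{proof} Suppose that $M(X)=1$. Shrink $X$ so that it is smooth, and apply Proposition \ref{fixed} with $X'$ a point and $S=1$. We get that the Taylor expansion of the generic point of $\widetilde X$ has trivial period. By Lemma \ref{taylor} the image of this point in $\Ig$ is defined over $k$.
\end{proof}

\begin{lemma}\label{everything} Assume that $M(A)\cong\mathrm{Sp}_{2g}$, and let $X\to\cC$ satisfy $M(X)=\mathrm{Sp}_{2g}$. Let $S$ be a Tate-linear subgroup normalised by $J(X)$. If $c(z)\in S(\cR)$ for some $z\in\Ig(K)$ above $I(A)$, then $S=H$.
\end{lemma}
\begin{proof} Write $D=\bigoplus D_i$ for the slope decomposition, and let $\mathfrak u$ be the Lie algebra of the unipotent radical of the stabiliser of the slope filtration in $\mathrm{Sp}(D)$. Under Dieudonn\'e theory $H$ corresponds to $\mathfrak u$, and $S$ corresponds to a Lie subalgebra $\mathfrak u_S\subseteq\mathfrak u$ (see section 4.1 of \cite{CS1} and section 2 of \cite{Gr}). As in the previous proposition $J(X)$ is Zariski dense in the Levi subgroup, so the latter normalises $\mathfrak u_S$. The representation of this Levi subgroup on $\mathfrak u/[\mathfrak u,\mathfrak u]$ is multiplicity free, and each irreducible summand is the image of $\mathfrak u$ in a block joining two consecutive $D_i$. So if $S\neq H$, then one such block vanishes on $\mathfrak u_S$, and hence the same block of $c(z)$ is zero.

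Let $K_s$ be the separable closure of $k(Y)$ in $K$. Then $\tau$ identifies $K\otimes_{K_s}K$ with $K\otimes R_e$. Up to isogeny, $c(z)$ is the descent datum on $\mathbb X_K$ given by $A[p^\infty]$ over $K_s$. Consider the subquotient of the slope filtration of $A[p^\infty]$ (see \cite{Zi}) formed by the two slopes in question. Its unique splitting up to isogeny over $K$ descends to $K_s$, and then to $k(Y)$ by uniqueness. Shrink $Y$ so that $A$ and the slope filtration extend over it. Then the splitting extends over $Y$ by Corollary 1.2 of \cite{dJ}, so it is preserved by $\mathbf G(Y)$. But by Theorem \ref{monodromy} this group is the whole stabiliser of the slope filtration in the symplectic group, a contradiction.
\end{proof}

\begin{lemma}\label{fibres} Let $X\to\cC$ be as above and let $X\to T$ be a dominant map of irreducible $k$-varieties. Let $J_T\subseteq J(X)$ be the image of the Galois group of $k(X)\overline{k(T)}$. After replacing $X$ by a smooth dense open subset, every irreducible component $X'$ of a closed fibre is universally homeomorphic to a smooth variety, $M(X')$ is normal in $M(X)$, and $J(X')\subseteq J_T$.
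\end{lemma}
\begin{proof} Replace $T$ by a generically finite cover and $X$ by a purely inseparable one, and shrink both. We may then assume that $T$ is smooth and that $X\to T$ is smooth with geometrically connected fibres.

Let $X_1\to X$ be a connected finite \'etale Galois cover, and let $\Delta$ be the monodromy group of the geometric generic fibre. It is a normal subgroup of the Galois group. We have $X_1/\Delta=X\times_TT_1$, where $T_1$ is the normalisation of $T$ in a finite extension, because both sides are normal and finite over $X$ with the same function field. So the monodromy group of every closed fibre is contained in $\Delta$. It equals $\Delta$ over a dense open subset of $T$, as the number of geometric components of the fibres of $X_1\to T$ is generically constant.

The inclusion, applied to all finite quotients of $J(X)$, gives the last claim. It also shows that the $\ell$-adic monodromy group of a closed fibre is contained in that of the geometric generic fibre. The latter is a compact $\ell$-adic Lie group, so its Frattini subgroup is open, and equality can be tested on a single cover $X_1$. So equality holds over a dense open subset of $T$, and the normality follows.
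\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}] Let $V\subseteq\cC_K$ be irreducible and closed, with $V(K)\cap I'(A)$ dense in it. Since $K$ is countable, we can choose a sequence $z_n$ in this set such that $z^*$ lies over the generic point of $V$. We use the notation of the previous section. By the proof of Theorem \ref{prime-to-p} we have $r=1$, and $V$ is the fibre of $Z$ over $y$. By Proposition \ref{fibration} it is enough to show that $d=0$.

Shrink $Z^\circ$ so that Lemma \ref{fibres} applies to $b:Z^\circ\to\mathbb A^d$. Choose $n$ such that $(y,z_n)\in Z^\circ(K)$ and $b(\xi_n)\in\mathbb A^d(k)$. Let $Y_n\subseteq Z^\circ$ be the closure of $(y,z_n)$ over $k$, and let $Z'$ be the component of a closed fibre of $b$ which contains $Y_n$.

We claim that $M(Z')=M(Z)$. Let $\mathfrak m$ be the ideal of $\mathrm{Lie}\,M(Z)$ complementary to the ideal $\mathrm{Lie}\,M(Z')$. After passing to a finite \'etale cover of $Z^\circ$ and descending to a large finite field, $\mathfrak m$ is a lisse subsheaf of $\End(V_\ell)$. It commutes with $M(Y_n)$, which an isogeny identifies with $M(A)$. Since $A$ is rigid, the restriction of $\mathfrak m$ to the generic point of $Y_n$ lies in $\End(A)\otimes\mathbb Q_\ell$. So at some closed point all Frobenius eigenvalues of $\mathfrak m$ are roots of unity.

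Fix a place of $\overline{\mathbb Q}$ above $p$. By Theorem 1.3.3 of \cite{DK} each of the sheaves $\mathfrak m$ and $\End(V_\ell)/\mathfrak m$ has a generic Newton polygon. It is attained on a non-empty set of closed points which is open on every curve, and the Newton polygon at any closed point lies on or above it, with the same end points. The Newton polygon of $\End(V_\ell)$ is constant, since we are in a leaf. Hence that of $\mathfrak m$ is constant, too, and all its slopes are zero. The Frobenius eigenvalues of $\mathfrak m$ are quotients of Weil numbers of the same weight and of bounded degree, and we have shown that they are units above $p$. So they are roots of unity of bounded order. By the Chebotarev density theorem a fixed power of every element of $M(Z)$ acts unipotently on $\mathfrak m$. As $\mathfrak m$ is semi-simple, it is zero. This proves the claim.

Now suppose that $d>0$. Using the coordinates in the proof of Proposition \ref{fibration}, let $\alpha:\cF\to\cF\otimes R_1$ be the lift of the identity which sends $b_1^{1/p^\nu}$ to $b_1^{1/p^\nu}+t_1^{1/p^\nu}$ and fixes the other coordinates and their roots. Then $\alpha(\eta)=\eta h$ for a period $h$ of $\widetilde Z$. By Lemma \ref{fibres} every $j\in J(Z')$ is the image of an element of $\Gamma$ acting trivially on $\cF_1$. So conjugation by $j$ preserves $\Phi$, by part $(ii)$ of Proposition \ref{invariants}, and
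$$(\eta h)\cdot h^{-1}jhj^{-1}\in\cZ(\cF\otimes R_1).$$
By Lemma \ref{gap} we get $h^{-1}jhj^{-1}\in S$ for all $j\in J(Z')$ close to $1$. The group $S$ is normalised by $J(Z)$, which is the image of $\Gamma$. So $h\in S$ by Proposition \ref{fixed}. Then $\alpha$ fixes $\cF_1$. This is absurd, since it moves $b_1^{1/p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{big}] Let $(z_n)$ be a sequence in $V(K)\cap I(A)$, and use the notation of the previous section. For almost all $n$ the image of $\xi_n$ is a smooth point of $Z$, so $M(Z)$ contains a copy of $M(A)$. Hence $M(Z)=\mathrm{Sp}_{2g}$.

Let $1\leq i\leq r$, and suppose that $z^*$ is not algebraic over $k(y_i)$. We show that $h_i\in S$. Apply Lemma \ref{fibres} to the $i$-th projection $Z\to Y$. A general component $Z'$ of a closed fibre has non-constant image in $\cC$. So the normal subgroup $M(Z')$ is non-trivial by Corollary \ref{constant}, and it equals $\mathrm{Sp}_{2g}$. Every $j\in J(Z')$ is the image of some $\gamma\in\Gamma$ acting trivially on the $i$-th factor of $P$. Then $\gamma^{-1}\mu_i\gamma=(\sigma_i,jh_ij^{-1})$, and hence
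$$\mu_i^{-1}\gamma^{-1}\mu_i\gamma=(\mathrm{id},jh_ij^{-1}h_i^{-1})$$
is a motion. By Corollary \ref{fibre}, with $L$ the fraction field of $\cO(P)$, we get $jh_ij^{-1}h_i^{-1}\in S$. Proposition \ref{fixed}, applied to $h_i^{-1}$, gives $h_i\in S$.

If this happened for every $i$, then $c(\tilde z_n)$ would lie in $S(\cR)$ by Proposition \ref{flows}, and $S=H$ by Lemma \ref{everything}. The fibre of $Z\to Y^r$ through the image of $\xi_n$ would then contain a component of $\cC_K$. This is impossible, because this fibre lies in $V$.

So $z^*$ is algebraic over $k(y_i)$ for some $i$, that is, $z^*=a_i^*(w)$ for a point $w\in\cC(K)$. Then $z_n=a_{i,n}(w)$ for almost all $n$. The point $a_{i,n}(w)$ is the image under $\Fr^{m_{i,n}}$ of one of the finitely many conjugates of $w$ over $\mathbb F_q(Y)$. Hence almost all $z_n$ lie in a single Frobenius orbit. If all $z_n$ lie in $I'(A)$, then $r=1$ and $m_1=0$, so almost all $z_n$ are equal. Since the sequence was arbitrary, both claims follow.
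\end{proof}

\end{document}
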